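\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,fullpage}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{subsection}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}
\newcommand{\Hy}{\mathbb H}
\newcommand{\Sc}{\mathcal S}
\newcommand{\mm}{\mathbf m}
\newcommand{\nn}{\mathbf n}
\newcommand{\FJ}{\mathrm{FJ}}
\newcommand{\tr}{\operatorname{tr}}

\title[Fourier coefficients and the Hasse principle]{Fourier coefficients of Siegel cusp forms\\ and\\ the Hasse principle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\pi$ be an irreducible representation generated by Siegel cusp forms of degree $n\ge2$, arbitrary level and weight $k$, where $k-\frac n2$ is an integer $\ge2$. We determine which rational classes of quadratic forms carry a non-zero Fourier coefficient of $\pi$. The only obstructions are local, unless $\pi$ is an Ikeda lift. In that case there is exactly one more, the vanishing of a central $L$-value. This extends a theorem of Waldspurger from degree one to every degree. As an application, a tempered eigenform of level one and even degree $n\ge4$ has a non-zero Fourier coefficient in every positive definite rational class.
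\end{abstract}

\maketitle

\section*{Introduction}

The Fourier coefficients of a cusp form on a symplectic or metaplectic group are indexed by quadratic forms. Whether the $T$-th coefficient vanishes on an entire automorphic representation depends only on the rational class of $T$, and one would like to know which classes survive. For elliptic forms of half-integral weight the answer is due to Waldspurger~\cite{W1,W2}. Apart from unary theta series, the class of $d$ survives if and only if
\begin{enumerate}
\item every local component has a Whittaker functional of index $d$, and
\item the central $L$-value of the Shimura lift, twisted by $\chi_d$, is non-zero.
\end{enumerate}
In this paper we answer the same question in higher degree. Fix $n\ge2$ and a weight $k$ with
\[
k-\tfrac n2\in\Z,\qquad k-\tfrac n2\ge2 .
\]
Thus $k$ is integral for even $n$ and half-integral for odd $n$. This is the parity in which Ikeda lifts exist, and in which the elliptic forms obtained from Fourier--Jacobi expansions have half-integral weight.

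Let $\pi$ be an irreducible module, under the finite adelic group, of holomorphic cusp forms
\[
F(Z)=\sum_{T>0}a(F,T)e(\tr TZ)
\]
of degree $n$ and weight $k$. Let $V$ be a positive definite quadratic space of dimension $n$ over $\Q$. We say that $V$ \emph{occurs in $\pi$} if $a(F,T)\neq0$ for some $F\in\pi$ and some Gram matrix $T$ of $V$. We say that $V$ \emph{occurs in $\pi_p$} if the corresponding twisted Jacquet module of $\pi_p$ is non-zero. Ikeda lifts are normalized in Subsection~\ref{s:ikeda}. Our main result is the following.\bigskip

\textbf{Theorem~\ref{t:main}.} \emph{Let $S$ be a finite set of primes, containing $2$, outside which $\pi$ and $V$ are unramified.
\begin{enumerate}
\item If $\pi$ is not an Ikeda lift, then $V$ occurs in $\pi$ if and only if it occurs in $\pi_p$ for all $p\in S$.
\item If $\pi$ is an Ikeda lift of $\tau$, then $V$ occurs in $\pi$ if and only if it occurs in $\pi_p$ for all $p\in S$ and $L(\frac12,\tau\otimes\chi_{\det V})\ne0$.
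\end{enumerate}}\bigskip

For tempered forms of level one the local conditions are automatic.\bigskip

\textbf{Corollary~\ref{c:level1}.} \emph{Let $n\ge4$ be even, and let $F$ be a cuspidal Hecke eigenform for $Sp(2n,\Z)$ of weight $k\ge\frac n2+2$ whose standard Satake parameters all have absolute value one. Then every positive definite rational matrix of size $n$ is $GL_n(\Q)$-equivalent to a matrix $T$ with $a(F,T)\ne0$.}\bigskip

For instance, $a(F,X^tX)\neq0$ for some rational square matrix $X$.

That \emph{some} non-degenerate class occurs is obvious for holomorphic cusp forms, and is a theorem of Li~\cite{Li} in general. The method of Howe~\cite{Howe} allows one to prescribe the class at finitely many places. A different line of work produces non-zero coefficients of fundamental or prime discriminant; see Saha~\cite{Saha}, B\"ocherer--Das~\cite{BD}, Anamby--Das~\cite{AD} and Das--Sarkar~\cite{DS}. These results give many discriminants, but do not allow the square class of the discriminant to be chosen in advance. For Ikeda lifts, the dependence on central values is visible in the Fourier expansions of Ikeda~\cite{Ik2} and Ikeda--Yamana~\cite{IY}. The main new assertion is therefore part~(1): for every other $\pi$, there is no global obstruction.

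The proof has two halves. In degree two we study the theta lift to $O(V\oplus\Hy^2)$, where $\Hy$ is the hyperbolic plane. The link between this lift and Fourier coefficients on $Sp(4)$ has been used by Prasad--Takloo-Bighash~\cite{PT} and Furusawa--Morimoto~\cite{FM}. The doubling method, in the form of the inner product formula of Gan, Qiu and Takeda~\cite{GQT}, shows that the lift is non-zero. On the orthogonal group the relevant Fourier--Jacobi coefficients have \emph{integral} weight, and for these no central value intervenes.

In higher degree we descend to degree two. The difficulty is that a Fourier--Jacobi coefficient acquires new ramification, at primes where we have no control of its local components. We construct an index which introduces only one new prime, and use the product formula to show that the local condition holds there. This step adapts ideas from~\cite{Saha,BD}, including the use of a theorem of Iwaniec on prime values of quadratic polynomials.

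We do not treat the opposite parity, or the weights $\frac n2$ and $\frac n2+1$. Arthur's classification~\cite{Ar} and its consequences in~\cite{GI,GT} are used in Section~\ref{s:recognize}, and nowhere else.

The paper is arranged as follows. Section~\ref{s:prelim} contains the definitions and a lemma on Jacobi groups. Section~\ref{s:statement} states the criterion in degree two. Section~\ref{s:local} treats the local integrals, and Section~\ref{s:proof2} proves the criterion. The descent is carried out in Section~\ref{s:descent}. Section~\ref{s:recognize} shows how to recognize Ikeda lifts, and Section~\ref{s:main} completes the proofs.

\subsection*{Notation}
We write $\A$ and $\A_f$ for the adeles and the finite adeles of $\Q$, and $[H]=H(\Q)\backslash H(\A)$. Let $e(x)=e^{2\pi ix}$, and let $\psi$ be the character of $\Q\backslash\A$ with $\psi_\infty=e$. The character attached to $\Q(\sqrt a)$ is $\chi_a$. For a finite set $S$ of primes, $\Z_S=\Z[1/p:p\in S]$. Schwartz spaces are denoted by $\Sc(\cdot)$.

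We identify a quadratic space with any of its Gram matrices, denote its quadratic form by $q$, and put $T[A]=A^tTA$. A space is \emph{unramified} at an odd prime $p$ if it has a Gram matrix in $GL_n(\Z_p)$.

Let $G_n=Sp(2n)$, with metaplectic cover $\widetilde G_n$. Put
\[
\mm(A)=\begin{pmatrix}A&0\\0&(A^t)^{-1}\end{pmatrix},\qquad
\nn(b)=\begin{pmatrix}1&b\\0&1\end{pmatrix}.
\]
Let $N$ be the group of the $\nn(b)$, and let $\psi_T(\nn(b))=\psi(\tr Tb)$. We use the canonical splittings of the cover over unipotent groups, over $\mm(SL_n)$, over $G_n(\Q)$, and over $G_n(\Z_p)$ for odd $p$.

\section{Fourier and Fourier--Jacobi coefficients}\label{s:prelim}

\subsection{Assumptions}
Let $\mathfrak S^n_k$ be the space of holomorphic cusp forms of degree $n$, weight $k$ and all congruence levels. It is an admissible unitary module for $\widetilde G_n(\A_f)$, and hence a direct sum of irreducible modules. Throughout, $n$ and $k$ are as in the introduction, and $\pi=\otimes_p\pi_p$ is an irreducible submodule of $\mathfrak S^n_k$.

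The \emph{support} of $F$ is the set of $T$ with $a(F,T)\ne0$. For $b$ finite adelic and $A\in SL_n(\Q)\subset SL_n(\A_f)$ we have
\begin{equation}\label{e:equiv}
a(\nn(b)F,T)=\psi(\tr Tb)\,a(F,T),\qquad a(\mm(A)F,T)=a(F,T[A]).
\end{equation}
For $A\in GL_n(\Q)$ the second identity holds up to a non-zero factor. We call $F$ \emph{unramified} at $p$ if it is fixed by $G_n(\Z_p)$.

\subsection{Local spectra}
Let $w$ be a vector in a smooth representation of a $p$-adic vector group. Its \emph{spectrum} is the set of characters in whose twisted coinvariants $w$ has non-zero image. The spectrum is empty only for $w=0$. For an open and closed set $\mathcal U$ of characters, there is a finite linear combination $e_{\mathcal U}w$ of translates of $w$ which has the same image as $w$ at the points of $\mathcal U$, and zero image elsewhere.

We write $\pi_{p,T}$ for the $(N,\psi_T)$-coinvariants of $\pi_p$. This is a module for $SO(T)(\Q_p)$. By definition, $V$ occurs in $\pi_p$ if $\pi_{p,V}\ne0$. On a cusp form, $e_{\mathcal U}$ deletes the coefficients with $T\notin\mathcal U$. It does not affect invariance properties at other primes.

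\subsection{Fourier--Jacobi coefficients}
Let $M$ be a positive definite rational matrix of size $r<n$. For $\phi\in\Sc(\mathrm{Mat}_{r,n-r}(\A_f))$, let $\theta_\phi$ be the Jacobi theta function of index $M$ whose archimedean component is the Gaussian. Integrating $F\overline{\theta_\phi}$ over the adelic quotient of the Heisenberg group gives a form
\[
\FJ_M(F,\phi)\in\mathfrak S^{n-r}_{k-r/2}.
\]
This is the adelic version of the theta decomposition~\cite{Ik1}. It is equivariant for $\widetilde G_{n-r}(\A_f)$, and for a suitable Haar measure
\begin{equation}\label{e:FJ}
a(\FJ_M(F,\phi),T')=\int a\Big(\mm\begin{pmatrix}1&\beta\\0&1\end{pmatrix}F,\,M\oplus T'\Big)\overline{\phi(\beta)}\,d\beta .
\end{equation}
A \emph{constituent of $\FJ_M(\pi)$} is an irreducible submodule of the span of these forms.

\begin{lemma}\label{l:FJ}
Suppose that $2\in S$, that $F$ is unramified outside $S$, and that $M\in GL_r(\Z_S)$. Fix $T'$, a prime $\ell\in S$ and $s\in SO(T')(\Q_\ell)$. There is $\phi$ such that $h=\FJ_M(F,\phi)$ is unramified outside $S$ and
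\[
a(h,T')=a(F,M\oplus T'),\qquad a(\mm(s)h,T')=a(\mm(1\oplus s)F,M\oplus T').
\]
\end{lemma}
\begin{proof}
Outside $S$, take $\phi_p$ to be the characteristic function of the integral matrices. At the primes of $S$, take a multiple of the characteristic function of a sufficiently small lattice. Now apply~\eqref{e:FJ} and equivariance.
\end{proof}

\subsection{Ikeda lifts}\label{s:ikeda}
Let $\gamma$ be the Weil factor in the Weil representation of the form $x^2$, so that $\gamma^2=\chi_{-1}$. For a character $\mu$ of $\Q_p^\times$, let $I_n(\mu)$ be obtained by normalized induction from the character $(\gamma^n\mu)\circ\det$ of the Siegel parabolic.

Let $\tau$ be a cuspidal representation of $PGL_2(\A)$, with $\tau_p=\mu_p\times\mu_p^{-1}$ for almost all $p$. We call $\pi$ an \emph{Ikeda lift of $\tau$} if $\pi_p$ is a subquotient of $I_n(\mu_p)$ for almost all $p$. For even $n$, the classical lift of an elliptic eigenform is thus a lift of its twist by $\chi_{-1}^{n/2}$.

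The local Fourier--Jacobi functor is exact. It takes $I_n(\mu)$ to $I_{n-r}(\mu\chi_{\det M})$, since only the open orbit of the Jacobi group on the Lagrangian Grassmannian contributes; see~\cite[\S2.3]{At}. Hence:

\begin{lemma}\label{l:ikedaFJ}
If $\pi$ is an Ikeda lift of $\tau$, then every constituent of $\FJ_M(\pi)$ is an Ikeda lift of $\tau\otimes\chi_{\det M}$.
\end{lemma}

\subsection{A lemma on Jacobi groups}
Let $p$ be odd and $M$ a non-degenerate symmetric matrix over $\Z_p$. Let $J_M=H_M\rtimes SL_2$ be the Jacobi group of degree one and index $M$. The upper unipotent subgroup of $SL_2$, together with the Lagrangian in $H_M$ that it centralizes, forms a vector group. We label its characters by pairs $(R,t)$, corresponding to the matrices $\left(\begin{smallmatrix}M&R\\R^t&t\end{smallmatrix}\right)$.

\begin{lemma}\label{l:jacobi}
Suppose $M=M_0\oplus M_1$, where $M_0$ is unimodular, possibly of size zero, and $M_1$ has positive size. Let $w\neq0$ be a $J_M(\Z_p)$-fixed vector in a smooth representation of $\widetilde J_M(\Q_p)$ of index $M$. Then the spectrum of $w$ contains a point $(R_0,R_1,t)$ with $t-M_0^{-1}[R_0]\in\Z_p^\times$.
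\end{lemma}
\begin{proof}
By the Stone--von Neumann theorem, the representation is $\omega_{M_0}\otimes\varrho$, where $\omega_{M_0}$ is the Schr\"odinger--Weil representation and $\varrho$ has index $M_1$. Moreover $w=\phi_0\otimes w'$, where $\phi_0$ is the characteristic function of the integral vectors and $w'$ is fixed by $J_{M_1}(\Z_p)$.

If the assertion fails, then $w'$ is also fixed by $\nn(p^{-1})$. The stabilizer of $w'$ in $\widetilde{SL}_2(\Q_p)$ then maps onto $SL_2(\Q_p)$. So $w'$ is fixed by all $SL_2(\Q_p)$-conjugates of $H_{M_1}(\Z_p)$. These generate the whole Heisenberg group, whose center acts by a non-trivial character. This is a contradiction.
\end{proof}

\section{Statement of the criterion in degree two}\label{s:statement}

\subsection{Assumptions}
In Sections~\ref{s:statement}--\ref{s:proof2}, $\sigma$ is an irreducible submodule of $\mathfrak S^2_\kappa$, where $\kappa\ge3$ is an integer. We use the same letter for the cuspidal representation of $G_2(\A)$ which it generates. Thus $\sigma_\infty$ belongs to the holomorphic discrete series, and all forms in $\sigma$ have Fourier expansions supported on positive definite matrices.

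Let $W$ be a positive definite plane over $\Q$. Put $K=\Q(\sqrt{-\det W})$ and $\chi=\chi_{-\det W}$. Let $S$ be a finite set of primes, containing $2$, outside which $\sigma$ and $W$ are unramified. We choose the Gram matrix of $W$ in $GL_2(\Z_S)$. Let $L^S(s,\sigma\times\chi)$ be the twisted partial $L$-function of degree five.

\begin{theorem}\label{t:two}
Suppose that $W$ occurs in $\sigma_p$ for all $p\in S$, and that $L^S(s,\sigma\times\chi)$ does not have a zero at $s=1$. Then $W$ occurs in $\sigma$.
\end{theorem}

\subsection{The theta lifts}
For $r=0,1,2$ put $W_r=W\oplus\Hy^r$. Let $\omega_r$ be the Weil representation of $G_2\times O(W_r)$. For $\Phi\in\omega_r$ and $\varphi\in\sigma$ define
\[
\Theta^{(r)}(h)=\int_{[G_2]}\theta_\Phi(g,h)\overline{\varphi(g)}\,dg .
\]

Let $J=H\rtimes SL_2\subset G_2$ be the stabilizer of the first basis vector $e_1$. Let $r\ge1$ and $Y=W_{r-1}$. The representation $\omega_{r-1}$ acts on functions of $(x,y)\in Y\times Y$. The group $J$ does not move $x$. It acts in the variable $y$ through a representation $\omega^x$, in which the center of $H$ acts by $z\mapsto\psi(q(x)z)$. An element $s\in O(Y)$ intertwines $\omega^x$ with $\omega^{sx}$.

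We realize $\omega_r$ in the mixed model, on functions $\Phi(w;x,y)$ with $w$ in the symplectic space of dimension four. The group $G_2$ acts linearly on $w$, and by $\omega_{r-1}$ in $(x,y)$. The stabilizer in $O(W_r)$ of an isotropic line in the last copy of $\Hy$ has Levi factor $L=GL_1\times O(Y)$ and unipotent radical $U\simeq Y$. We label the characters $\psi_x$ of $U$ by $x\in Y$, in such a way that $U$ multiplies $\Phi(e_1;x,y)$ by $\psi_x$.

If $Y=W_1$ and $x\in W$, a partial Fourier transform gives
\begin{equation}\label{e:split}
\omega^x=\omega^x_W\otimes\Sc(\Q_v^2).
\end{equation}
Here $\omega^x_W$ is the representation attached to $W$, and $J$ acts on $\Q_v^2$ linearly through $SL_2$.

\subsection{The inner product formula}
We use~\cite[Theorem 2]{GQT} in the following form. Suppose that the lifts of $\sigma$ to $O(W_0)$ and $O(W_1)$ vanish, and that all its local lifts to $O(W_2)$ are non-zero. Then $\Theta^{(2)}$ is cuspidal, and $L^S(s,\sigma\times\chi)$ is holomorphic at $s=1$. For factorizable data unramified outside $S$,
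\begin{equation}\label{e:rallis}
\|\Theta^{(2)}\|^2=c\,\Big(L^S(s+\tfrac12,\sigma\times\chi)\prod_{v\in S\cup\{\infty\}}Z_v(s)\Big)\Big|_{s=1/2},\qquad c\ne0 .
\end{equation}
Here $Z_v(s)$ is the doubling integral of the standard section attached to $\Phi_v\otimes\overline{\Phi_v}$. When it converges absolutely near $s=\frac12$,
\[
Z_v(\tfrac12)=\int_{G_2(\Q_v)}\langle\omega_2(g)\Phi_v,\Phi_v\rangle\,\overline{\langle\sigma_v(g)\varphi_v,\varphi_v\rangle}\,dg .
\]
If this integral is non-zero, so is the local lift. For $p\notin S$ the local lift is non-zero, because the normalized doubling integral is non-zero on unramified data.

\section{The local integral at the ramified and infinite places}\label{s:local}

\subsection{Good vectors}
Fix $v\in S\cup\{\infty\}$. In this section all groups and spaces are taken over $\Q_v$, and $Y=W_1$. Put
\[
\mathcal Y_v=\{x\in Y: q(x)\text{ is a non-zero value of }q\text{ on }W\}.
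\]
This set is stable under $L$.

Let $B$ be a closed unimodular subgroup of $G_2$. Let $\phi$ be a vector in a unitary representation of $B$, with matrix coefficient $c_\phi(b)=\langle b\phi,\phi\rangle$. We call $\phi$ \emph{good for $B$} if $c_\phi$ is integrable on $B$, has compact support when $v$ is finite, and satisfies
\[
Z_B(\phi,\xi):=\int_Bc_\phi(b)\overline{\langle\sigma_v(b)\xi,\xi\rangle}\,db\ne0
\]
for some smooth vector $\xi\in\sigma_v$.

\begin{lemma}\label{l:induce}
Let $B'\subset G_2$ be a closed unimodular subgroup which acts linearly on a space $E$, preserving Haar measure. Suppose $e\in E$ has open orbit and stabilizer $B$. Let $\varrho$ be a unitary representation of $B'$, and let $\phi\in\varrho$ be a smooth vector which is good for $B$. Choose a smooth local section $t$ with $t(w)e=w$ and $t(e)=1$. Then
\[
\Phi(w)=\delta(w)\varrho(t(w))\phi
\]
is good for $B'$ in $L^2(E)\otimes\varrho$, whenever $\delta\ge0$ is a test function of integral one supported sufficiently near $e$.
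\end{lemma}
\begin{proof}
We have
\[
c_\Phi(g)=\int\delta(w')\delta(gw')\,c_\phi\big(t(gw')^{-1}g\,t(w')\big)\,dw'.
\]
For fixed $w'$, write $g=t(w)\,b\,t(w')^{-1}$, so that $dg=dw\,db$. This proves integrability and the assertion about supports. It also gives
\[
Z_{B'}(\Phi,\xi)=Z_B(\phi,\xi_\delta),\qquad \xi_\delta=\int\delta(w)\sigma_v(t(w))^{-1}\xi\,dw .
\]
As the support of $\delta$ shrinks, $\xi_\delta$ tends to $\xi$ in norm.
\end{proof}

\subsection{Non-vanishing of the local integral}

\begin{proposition}\label{p:local}
Suppose that $v=\infty$, or that $W$ occurs in $\sigma_v$. There are $\Phi_v$ and $\varphi_v$ such that $Z_v(s)$ converges absolutely near $s=\frac12$ and $Z_v(\frac12)\neq0$. For finite $v$, the $U$-spectrum of $\Phi_v$ can be taken inside $\mathcal Y_v$.
\end{proposition}
\begin{proof}
Let $B$ be the maximal unipotent subgroup consisting of the elements $\nn(b)u_\lambda$, where $u_\lambda=\mm\left(\begin{smallmatrix}1&\lambda\\0&1\end{smallmatrix}\right)$. Take an orthogonal basis $(x_0,y_0)$ of $W$, with Gram matrix $T_0$. Let $\phi\ge0$ be a test function on $W\times W$, positive at $(x_0,y_0)$ and supported near this point.

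The Gram map is a submersion at $(x_0,y_0)$. Therefore
\[
c_\phi(\nn(b)u_\lambda)=\int\Psi_\lambda(T)\psi(\tr Tb)\,dT ,
\]
where $\Psi\ge0$ is a test function of $(\lambda,T)$, positive at $(0,T_0)$ and supported near it. In particular $c_\phi$ is integrable, and has compact support for finite $v$.

For finite $v$, choose $\xi$ whose spectrum contains $T_0$. We may assume that $u_\lambda$ fixes $\xi$ on the support of $\Psi$. By Fourier inversion, $Z_B(\phi,\xi)$ is the integral of $\Psi$ against $d\lambda$ and the positive measure $\mathcal U\mapsto\|e_{\mathcal U}\xi\|^2$. It is therefore positive. For $v=\infty$, realize $\sigma_\infty$ on $L^2$ of the cone of positive definite matrices. The lowest weight vector $\xi$ and its translates by the $u_\lambda$ are positive functions, and the same computation applies. So $\phi$ is good for $B$.

Apply Lemma~\ref{l:induce} with $B'=J$ and $E=\Q_v^2$. By~\eqref{e:split}, we obtain a vector $\phi_1$ which is good for $J$. It is a function $x\mapsto\phi_1(x)\in\omega^x$ on a small neighborhood of $x_0$ in $W$.

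We next spread $\phi_1$ to a neighborhood of $x_0$ in $Y$. For small $z\in\Hy$ put $s(z)=\exp(x_0\wedge z)\in SO(Y)$. The map $(x,z)\mapsto s(z)x$ from $W\times\Hy$ to $Y$ is a local isomorphism at $(x_0,0)$. Let $j(x,z)$ be the absolute value of its Jacobian. For a test function $\alpha$ of norm one supported near $0$, put
\[
\phi_2(s(z)x)=\alpha(z)\,j(x,z)^{-1/2}\,s(z)\phi_1(x).
\]
Then $\phi_2\in\Sc(Y\times Y)$, and it has the same matrix coefficient on $J$ as $\phi_1$. Its support in the first variable lies in $\mathcal Y_v$.

Apply Lemma~\ref{l:induce} again, with $B'=G_2$ and $E=\Q_v^4$. This gives $\Phi_v\in\omega_2$ which is good for $G_2$. Since $U$ commutes with $G_2$, the $U$-spectrum of $\Phi_v$ lies in $\mathcal Y_v$. For finite $v$ the integrand of $Z_v(s)$ has compact support, and we are done.

For $v=\infty$, the doubling integral of a discrete series representation converges for $\operatorname{Re}(s)\ge0$. Its value at $\frac12$ is continuous in $\Phi_\infty$ and $\varphi_\infty$. We may therefore replace both by vectors which are finite under the maximal compact subgroups.
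\end{proof}

\section{Proof of the criterion in degree two}\label{s:proof2}

\subsection{Fourier coefficients of the theta lifts}
We write $\Theta_x$ for the $\psi_x$-coefficient of $\Theta$ along $U$.

\begin{lemma}\label{l:vanish}
Suppose that $W$ does not occur in $\sigma$. Then $\Theta^{(0)}=\Theta^{(1)}=0$. Moreover $\Theta^{(2)}_x=0$ whenever $q(x)\le0$ or $q(x)\in q(W(\Q))$.
\end{lemma}
\begin{proof}
A rapidly decreasing function on $[G_1]$ or $[G_2]$ whose constant term along $N$ vanishes is orthogonal to the Siegel Eisenstein series. Taking the residue, we see that its integral is zero. For $r=0$ this applies to $\theta_\Phi\overline\varphi$, because the Gram matrix of two vectors in $W$ is either singular or equivalent to $W$. Hence $\Theta^{(0)}=0$.

Let $r\ge1$. In the mixed model, the term $w=0$ of the theta kernel is invariant under $U$ and gives a lift to $O(W_{r-1})$. By induction it contributes nothing. The other vectors $w$ form one orbit under $G_2(\Q)$, and so
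\begin{equation}\label{e:unfold}
\Theta^{(r)}_x(h)=\int_{J(\Q)\backslash G_2(\A)}\overline{\varphi(g)}\sum_{y\in Y(\Q)}\omega_r(g,h)\Phi(e_1;x,y)\,dg .
\end{equation}
Integration over the center of $H$ selects the Fourier coefficients of $\varphi$ with $T_{11}=q(x)$. Thus~\eqref{e:unfold} vanishes if $q(x)\le0$.

In the remaining case, Witt's theorem allows us to assume $x\in W$. Fix $g$ and integrate first over $[J]g$. By~\eqref{e:split} and continuity, it suffices to show that $\int_{[SL_2]}\Xi E=0$, where
\[
\Xi(g_1)=\int_{[H]}\overline{\varphi(ug_1g)}\,\theta^x(ug_1)\,du .
\]
Here $\theta^x$ is a theta function for $\omega^x_W$. For $r=1$ we have $E=1$. For $r=2$ we have $E(g_1)=\sum_{\eta\in\Q^2}\phi(g_1^{-1}\eta)$, with $\phi\in\Sc(\A^2)$.

The constant term of $\Xi$ involves only the Fourier coefficients of $\varphi$ at the Gram matrices of pairs $(x,y)$ with $y\in W$. It therefore vanishes. Consequently $\Xi$ is orthogonal to the constants and, by unfolding, to the sum over $\eta\ne0$.

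For $r=1$ the two cases cover every $x$, so $\Theta^{(1)}=0$.
\end{proof}

\subsection{Cusp forms on $SL(2)$}

\begin{lemma}\label{l:sl2}
Let $\Sigma\supset S$ be a finite set of primes. Let $\rho$ be an irreducible cuspidal subrepresentation of $L^2([SL_2])$, unramified outside $\Sigma$, with a non-zero $t_0$-th Fourier coefficient. Let $\mathcal C\subset\Q^\times$ be a coset of the group of norms from $K^\times$. Suppose that $t_0^{-1}\mathcal C$ consists of local norms at $\Sigma\cup\{\infty\}$, and that $\mathcal C$ consists of local norms elsewhere. Then $\rho$ has a non-zero $t$-th Fourier coefficient for some $t\in\mathcal C$.
\end{lemma}
\begin{proof}
By~\cite{LL} and multiplicity one for $SL(2)$~\cite{Ram}, $\rho$ is contained in the restriction of a cuspidal representation $\Pi$ of $GL_2(\A)$. Moreover, the $t$-th coefficient of $\rho$ is non-zero as soon as every $\rho_v$ is $\psi_t$-generic. After twisting, we may assume that $\Pi$ is unramified outside $\Sigma$.

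Call a prime $p\notin\Sigma$ \emph{free} if the Hecke eigenvalue of $\Pi$ at $p$ is non-zero. For free $p$, the representation $\rho_p$ is $\psi_t$-generic for all $t$. For the other $p\notin\Sigma$, it is $\psi_t$-generic exactly when $v_p(t)$ is even.

Let $a$ be the product of the inert primes $p\notin\Sigma$ with $v_p(t_0)$ odd. These primes are free. They are exactly the places where $t_0^{-1}\mathcal C$ does not consist of local norms. By the product formula, $\chi(a)=1$.

We claim that there is a product $a'$ of free split primes such that $aa'$ is a square in $\Q_p$ for all $p\in\Sigma$. Let $\eta$ be a Dirichlet character with $\eta^2=1$, unramified outside $\Sigma$, and trivial on all free split primes. By duality, it is enough to show that $\eta(a)=1$.

For $p\notin\Sigma$, the Satake parameter of $\Pi\boxplus(\Pi\otimes\chi)$ is stable under multiplication by $\eta(p)$. Indeed, if $\eta(p)=-1$, then $p$ is inert or is not free. By~\cite{JS2}, $\Pi\otimes\eta$ is isomorphic to $\Pi$ or to $\Pi\otimes\chi$. So one of $\eta$ and $\eta\chi$ is trivial on all free primes. In both cases $\eta(a)=1$, which proves the claim.

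Put $t=t_0aa'$. Every $\rho_v$ is $\psi_t$-generic, and $t\in\mathcal C$ by the Hasse norm theorem.
\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorem~\ref{t:two}]
Suppose that $W$ does not occur in $\sigma$. By Lemma~\ref{l:vanish} and Proposition~\ref{p:local}, the formula~\eqref{e:rallis} applies. It gives a non-zero cusp form $\Theta=\Theta^{(2)}$ for which
\begin{equation}\label{e:cond}
\Phi\text{ is unramified outside }S,\qquad \Phi_p\text{ has spectrum in }\mathcal Y_p\text{ for }p\in S .
\end{equation}
These conditions are preserved by those elements of $L(\A_f)$ which are integral outside $S$. Together with $L(\Q)$ and $L(\R)$, such elements account for every determinant and spinor norm in $O(W_2)(\A)$, since $\A^\times=\Q^\times\R_{>0}\widehat\Z^\times$. By strong approximation for the spin group, we may thus assume that $\Theta$ is non-zero on $O(W_2)(\R)$.

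Let $Y=W_1$. By the support of $\Theta$ we mean the set of $x\in Y(\Q)$ such that $\Theta_x$ is non-zero on $O(W_2)(\R)$. It is not empty. Each of its elements lies in $Y(\Z_S)$, and $q(x)$ is a non-zero value of $W(\Q_v)$ for every $v\in S\cup\{\infty\}$.

Write $x=(x_1,b,x_2)$, with $b\in W$ and $q(x)=q(b)+x_1x_2$. For $\beta\in W(\Z_S)$, a unipotent element of $O(Y)(\Z_S)$ replaces $x_1$ by
\begin{equation}\label{e:move}
x_1-2(b,\beta)-x_2q(\beta).
\end{equation}
Translating $\Phi$ by this element preserves~\eqref{e:cond}. So we may assume that the support contains a vector with $x_1\ne0$.

The stabilizer of an isotropic plane in $\Hy^2$ contains a group $\mathcal J=\mathcal H\rtimes SL_2$, where $\mathcal H$ is the Heisenberg group of $W\otimes\Q^2$. We choose the plane so that $x_1$ gives the restriction of $\psi_x$ to the center of $\mathcal H$. For this central character, $\mathcal J$ is a Jacobi group of degree one and index $M=-x_1W$. The character $\psi_x$ has $t=x_2$ and $t-M^{-1}[R]=q(x)/x_1$.

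Consider the $x_1$-th coefficients of the theta lifts along the center of $\mathcal H$, restricted to $O(W_2)(\R)$. By strong approximation for $\mathcal J$, they form a smooth module for $\mathcal J(\A_f)$. Let $p\notin S$ divide $x_1$. Lemma~\ref{l:jacobi}, with $M_0$ of size zero, shows that the coefficient of $\Theta$ remains non-zero after projection to $\{x_2\in\Z_p^\times\}$. Doing this successively for all such $p$, we find $x$ in the support of $\Theta$ such that no prime outside $S$ divides both $x_1$ and $x_2$.

For this $x$, the polynomial~\eqref{e:move} in $\beta$ is non-zero modulo every $p\notin S$. It has degree at most two, and $p$ is odd. By the Chinese remainder theorem and one more translation, we may assume that $x_1\neq0$ and that no prime outside $S$ divides both $x_1$ and $q(x)$. Let $\Sigma$ consist of $S$ and the primes dividing $x_1$. For $p\in\Sigma\smallsetminus S$ the number $q(x)$ is a unit, and so is a value of $W(\Q_p)$.

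For $\phi\in\Sc(W(\A))$ and $h\in O(W_2)(\R)$ define
\[
f(g)=\int_{[\mathcal H]}\Theta(ugh)\overline{\theta_\phi(ug)}\,du ,
\]
where $\theta_\phi$ has index $M$. Since $W$ has even dimension, $f$ is a function on $[SL_2]$. It is bounded, because $\Theta$ is bounded and the norm of $\theta_\phi(\cdot\,g)$ in $L^2([\mathcal H])$ does not depend on $g$.

As in~\eqref{e:FJ}, the $t$-th Fourier coefficient of $f$ is an integral of $\Theta_{(x_1,0,t)}$ against a translate of $\overline\phi$. By Lemma~\ref{l:vanish}, $f$ is cuspidal, and its $t$-th coefficient vanishes identically for all $t$ in
\[
\mathcal C=x_1^{-1}\,q\big(W(\Q)\smallsetminus\{0\}\big).
\]
The same then holds on the closed subrepresentation generated by $f$.

On the other hand, put $t_0=q(x)/x_1$. An element of $\mathcal H(\Z_\Sigma)$ moves $x$ to $(x_1,0,t_0)$. As in Lemma~\ref{l:FJ}, we can choose $\phi$ and $h$ so that $f$ is unramified outside $\Sigma$ and has a non-zero $t_0$-th coefficient. Some irreducible summand $\rho$ of the representation generated by $f$ has these two properties. All the hypotheses of Lemma~\ref{l:sl2} now hold, and that lemma gives a contradiction.
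\end{proof}

\section{Descent to degree two}\label{s:descent}

In this section $n\ge3$, and $S$ is a finite set of primes, containing $2$, outside which $\pi$ and $V$ are unramified.

\subsection{Coefficients of corank at most one}

\begin{lemma}\label{l:corank}
Let $F\in\pi$ be non-zero and unramified outside $S$. Its support contains a matrix which has rank at least $n-1$ modulo every $p\notin S$.
\end{lemma}
\begin{proof}
The support consists of matrices over $\Z_S$. Suppose that it contains a matrix $T$ of rank at least $r$ modulo every $p\notin S$, where $0\le r\le n-2$. We show that $r$ can be increased by one.

After a change of basis in $SL_n(\Z)$, the upper left block of $T$ of size $r$ is invertible modulo every $p\notin S$ which divides $\det T$. Let $M$ be the upper left block of size $r+1$. Let $F_M$ be the part of the Fourier expansion of $F$ which has this block. By strong approximation for the Jacobi group, the series $F'_M$ with $F'\in\pi$ form a smooth module for $\widetilde J_M(\A_f)$. Here $SL_2$ acts in the coordinate numbered $r+2$.

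For each $p\notin S$ dividing $\det M$, let $e_p$ be the projection to the $p$-integral matrices of rank at least $r+1$ modulo $p$. First apply all the $e_p$ with $p\nmid\det T$. They retain the coefficient at $T$, so the image of $F_M$ is non-zero.

At each remaining $p$ we can split $M=M_0\oplus M_1$ over $\Z_p$, with $M_0$ unimodular of size $r$. By Lemma~\ref{l:jacobi}, $e_p$ does not annihilate a non-zero $F'_M$ when $F'$ is unramified at $p$. We apply these projections one after another.

The result is non-zero. So the support of $F$ contains a matrix with block $M$ whose rank is at least $r+1$ at all $p\notin S$ dividing $\det M$. At the other primes outside $S$, the block $M$ itself has rank $r+1$.
\end{proof}

\subsection{A particular choice of index}
We need the following theorem of Iwaniec~\cite{Iw}. An integral quadratic polynomial in two variables, with positive definite quadratic part and no fixed prime divisor, takes infinitely many prime values.

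\begin{lemma}\label{l:prime}
Let $T$ be a positive definite matrix over $\Z_S$ of rank at least $n-1$ modulo every $p\notin S$. Suppose that $T\simeq V$ over $\Q_p$ for all $p\in S$. Let $\ell\in S$, and let $\mathcal O$ be a non-empty open set of linearly independent $(n-2)$-tuples in $\Q_\ell^n$.

Then $\mathcal O$ contains a tuple of vectors in $\Z_S^n$ whose Gram matrix $M$ with respect to $T$ satisfies $\det M\in p_0\Z_S^\times$. Here $p_0\notin S$ is a prime such that $T\simeq V$ over $\Q_{p_0}$.
\end{lemma}
\begin{proof}
Let $\mathcal B$ be the set of primes outside $S$ dividing $\det T$. We may assume that $\mathcal O$ is a product of open sets. We construct $u_1,\dots,u_{n-2}$ successively, so that the Gram determinant of $u_1,\dots,u_r$ is a non-zero square modulo each prime of $\mathcal B$ and lies in $p_r\Z_S^\times$, for a prime $p_r\notin S\cup\mathcal B$.

Given $u_1,\dots,u_{r-1}$, let $g(u)$ be the Gram determinant of $u_1,\dots,u_{r-1},u$. This is a positive semi-definite quadratic form over $\Z_S$ of rank $n-r+1$. Its reduction is non-zero at every prime outside $S$:
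\begin{itemize}
\item Modulo a prime other than $p_{r-1}$, it has rank at least $n-r\ge2$.
\item Suppose $r>1$. Modulo $p_{r-1}$, the form $T$ is non-degenerate, and the span of $u_1,\dots,u_{r-1}$ has a radical spanned by one non-zero vector $z$. So $g(u)$ is a non-zero multiple of $(z^tTu)^2$.
\end{itemize}

Choose $u_0\in\Z_S^n$ in the prescribed $\ell$-adic open set, with $g(u_0)$ a non-zero square modulo each prime of $\mathcal B$. Let $c=\prod_{p\in S}p^{v_p(g(u_0))}$. Let $D$ be a product of sufficiently high powers of the primes in $S\cup\mathcal B$. Then
\[
P(y)=c^{-1}g(u_0+Dy)
\]
has integer coefficients, and its values are prime to $S\cup\mathcal B$. It has no fixed prime divisor.

Choose $y_1\in\Z^n$ with $P(y_1)$ prime to $P(0)$, and choose $y_2\in\Z^n$. We can arrange that $y_1,y_2$ are independent modulo the radical of $g$. By Iwaniec's theorem, $P$ takes a prime value at some $y\in\Z y_1+\Z y_2$. We put $u_r=u_0+Dy$.

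Finally, let $p_0=p_{n-2}$ and $\Delta=\det T/\det V$. The Hilbert symbol $(\Delta,\det M)_v$ is trivial for $v\in S\cup\{\infty\}$, because $\Delta$ is a square there. It is trivial for $v\in\mathcal B$, because $\det M$ is a square there. At all remaining primes except $p_0$, both entries have even valuation. By the product formula, $\Delta$ is a square in $\Q_{p_0}$. Since $T$ and $V$ are unramified at $p_0$, they are isometric there.
\end{proof}

\subsection{The descent}

\begin{proposition}\label{p:descent}
Suppose that $V$ occurs in $\pi_p$ for all $p\in S$. There are a decomposition $V\simeq M\oplus W$ with $\dim W=2$, a finite set $S'\supset S$, and a constituent $\sigma$ of $\FJ_M(\pi)$, such that:
\begin{enumerate}
\item $\sigma$ and $W$ are unramified outside $S'$, and $W$ occurs in $\sigma_p$ for all $p\in S'$.
\item If $SO(V)(\Q_\ell)$ acts non-trivially on $\pi_{\ell,V}$ for some prime $\ell$, then some functional $a(\cdot,T')$ on $\sigma$ is not invariant under $SO(T')(\A_f)$.
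\end{enumerate}
\end{proposition}
\begin{proof}
If there is a prime $\ell$ as in (2), fix one and add it to $S$. The Gram matrices of $V$ over $\Q_p$ form an open set. So for $p\in S$ we can choose $v_p\neq0$ in $\pi_p$ with spectrum in this set.

In case (2) we choose $v_\ell$ more carefully. Take $w\in\pi_\ell$ and $s_0\in SO(V)(\Q_\ell)$ such that $\mm(s_0)w-w$ has non-zero image in $\pi_{\ell,V}$. Put
\[
v_\ell=e_{\mathcal U}(\mm(s_0)w-w),
\]
where $\mathcal U$ is a small compact open neighborhood of the matrix $V$. Every $T\in\mathcal U$ has the form $V[A]$ with $A$ close to $1$. The element $s=A^{-1}s_0A$ of $SO(T)$ then satisfies $\mm(s)w=\mm(s_0)w$. Hence a functional on $\pi_{\ell,T}$ which is non-zero on $v_\ell$ cannot be invariant under $SO(T)(\Q_\ell)$.

Let $F=\otimes_pv_p$, with $v_p$ unramified for $p\notin S$. Take $T$ in its support as in Lemma~\ref{l:corank}. Then $T\simeq V$ over $\Q_p$ for all $p\in S$.

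In case (2), consider the functional $\lambda(w)=a(w\otimes\bigotimes_{p\ne\ell}v_p,T)$ on $\pi_\ell$. It is not invariant under $SO(T)(\Q_\ell)$. This group is generated by products of two reflections. So $\lambda$ is moved by the product of the reflections in some pair of vectors, and this is an open condition on the pair. We obtain a non-empty open set of non-degenerate planes $P$ such that $\lambda$ is not invariant under $SO(P)$. Let $\mathcal O$ be the set of bases of their orthogonal complements. If case (2) does not arise, take any $\ell\in S$ and any $\mathcal O$.

Apply Lemma~\ref{l:prime}, and put $S'=S\cup\{p_0\}$. The matrix $M$ is invertible over $\Z_{S'}$. After a change of basis in $SL_n(\Z_{S'})$, and the corresponding translation of $F$, we have $T=M\oplus T'$.

The space $V$ represents $M$ at the primes of $S'$, where $V\simeq T$. It does so at the other primes, where both spaces are unramified, and also at infinity. By the Hasse--Minkowski theorem, $V\simeq M\oplus W$ over $\Q$. By Witt cancellation, $W$ is unramified outside $S'$, and $W\simeq T'$ at the primes of $S'$.

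Lemma~\ref{l:FJ} now gives $h\in\FJ_M(\pi)$, unramified outside $S'$, with $a(h,T')\neq0$. In case (2), after changing the $\ell$-component of $F$, it gives such an $h$ with
\[
a(\mm(s)h,T')\ne a(h,T')\qquad\text{for some }s\in SO(T')(\Q_\ell).
\]
Some irreducible component of $h$ has the same property. Let $\sigma$ be the module it generates. In either case $T'$ occurs in $\sigma$, so $W$ occurs in $\sigma_p$ for all $p\in S'$.
\end{proof}

\section{Recognizing Ikeda lifts}\label{s:recognize}

\subsection{Degree two}
The following lemma collects known results.

\begin{lemma}\label{l:class}
Let $\sigma\subset\mathfrak S^2_\kappa$ be irreducible, with $\kappa\ge3$ an integer. One of the following holds.
\begin{enumerate}
\item For every quadratic character $\chi$, the function $L^S(s,\sigma\times\chi)$ has no zero at $s=1$.
\item $\sigma$ is an Ikeda lift, and each functional $a(\cdot,T')$ on $\sigma$ is invariant under $SO(T')(\A_f)$.
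\end{enumerate}
\end{lemma}
\begin{proof}
The forms in $\sigma$ are sums of restrictions of forms in cuspidal representations of $GSp(4)$. We may take all of these to be holomorphic of weight $\kappa$, with the same degree five $L$-function as $\sigma$. We use the classification in~\cite{GT}.

If one of them is of general or Yoshida type, this $L$-function is a product of $L$-functions of unitary cuspidal representations of general linear groups. Then (1) follows from~\cite{JS1}.

Otherwise all of them are CAP. Those associated to the Klingen or the Borel subgroup are theta lifts from binary quadratic spaces~\cite{PS,So}. A lift from a plane which is not positive definite has no positive definite Fourier coefficient. A scalar holomorphic lift from a positive definite plane has weight at most two~\cite{KV}. So only twists of Saito--Kurokawa representations remain. These are theta lifts from $\widetilde{SL}_2$, and their $T'$-th Fourier coefficients are invariant under $SO(T')(\A)$ by~\cite{PS}. This is case~(2).
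\end{proof}

\subsection{Higher degree}
By~\cite[Theorem 1.5.2]{Ar} for even $n$, and~\cite[Theorem 1.1]{GI} for odd $n$, the representation $\pi$ has a parameter $\boxplus_i\tau_i[d_i]$. Each $\tau_i$ is a self-dual cuspidal representation of some $GL(n_i)$. The sum $\sum n_id_i$ equals $2n+1$ for even $n$, and $2n$ for odd $n$. The representation $\tau_i$ is symplectic exactly when $d_i\equiv n\pmod 2$. For almost all $p$, the Satake parameters of $\pi_p$ are the numbers
\begin{equation}\label{e:arthur}
\delta\,p^{(d_i-1)/2-j},\qquad 0\le j<d_i ,
\end{equation}
where $\delta$ runs over the Satake parameters of $\tau_{i,p}$. By~\cite{JS2}, $p^{-1/2}<|\delta|<p^{1/2}$.

\begin{proposition}\label{p:recognize}
Let $n\ge3$. If $SO(V)(\Q_p)$ acts trivially on $\pi_{p,V}$ for every $p$, then $\pi$ is an Ikeda lift.
\end{proposition}
\begin{proof}
Choose a matrix $T=M\oplus d$ which occurs in $\pi$, with $M$ of size $n-1$. By Lemma~\ref{l:FJ}, $d$ occurs in some constituent $\rho$ of $\FJ_M(\pi)$. The weight of $\rho$ is half-integral and at least $\frac52$. Its Shimura lift is a holomorphic cusp form of even weight $2k-n$.

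Let $\alpha^{\pm1}$ be the Satake parameters of this lift at $p$. For almost all $p$ we have $|\alpha|=1$, by Deligne's theorem. We also have $\alpha^2\ne1$ for almost all $p$, since otherwise the Hecke field would contain $\sqrt p$ for infinitely many $p$. Fix a sufficiently large $p$ such that $T\simeq V$ over $\Q_p$.

There is a map $\pi_p\to\omega_M\otimes\rho_p$, equivariant for the Jacobi group, which sends the unramified vector $v_0$ to the product of the unramified vectors. Compose it with evaluation at $0$ on $\omega_M$, and with the $\psi_d$-Whittaker functional on $\rho_p$. This gives a functional $\lambda$ on $\pi_{p,T}$ with $\lambda(v_0)\neq0$.

Put $t=\mm(\operatorname{diag}(1,\dots,1,p^2))$. Evaluation at $0$ transforms under $t$ by $p^{-(n-1)}$. By the Hecke relations in half-integral weight~\cite{Sh}, the sequence $\lambda(t^jv_0)$, $j\ge0$, satisfies the linear recurrence with characteristic roots
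\begin{equation}\label{e:roots}
p^{-n-1}\alpha^{2},\qquad p^{-n-1}\alpha^{-2}.
\end{equation}
In particular, it is not eventually zero.

Let $U'$ be the unipotent radical of the stabilizer of the line through $e_n$. We claim that
\begin{equation}\label{e:germ}
\lambda(t^juv)=\lambda(t^jv)\qquad(u\in U',\ v\in\pi_p,\ j\text{ sufficiently large}).
\end{equation}
For $u\in U'\cap N$ this holds because $t^jut^{-j}\to1$. It remains to treat $u=\mm(A)$, with $A=\left(\begin{smallmatrix}1_{n-1}&0\\x&1\end{smallmatrix}\right)$.

The functional $\lambda\circ t^j$ factors through $\pi_{p,T_j}$, where $T_j=M\oplus p^{4j}d$ is isometric to $V$. By hypothesis it is invariant under $SO(T_j)(\Q_p)$. The matrix
\[
X_j=\begin{pmatrix}0&-p^{4j}dM^{-1}x^t\\x&0\end{pmatrix}
\]
lies in the Lie algebra of $SO(T_j)$. Its Cayley transform $A_j=(1+\frac12X_j)(1-\frac12X_j)^{-1}$ lies in $SO(T_j)$ and tends to $A$. For large $j$ we have $\mm(A_j)v=\mm(A)v$. This proves~\eqref{e:germ}.

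So the sequence $\lambda(t^jv)$, taken modulo eventually zero sequences, depends only on the image of $v$ in the Jacquet module along $U'$. The eigenvalues of $t$ on that module have the form $p^{-2n}\beta^2$, with $\beta$ a Satake parameter of $\pi_p$. Comparing with~\eqref{e:roots}, we find such a $\beta$ with
\[
\beta^2=p^{n-1}\alpha^{\pm2}.
\]

By~\eqref{e:arthur}, $\beta$ comes from a summand with $d_i\ge n$. This $\tau_i$ is not a character of order at most two, because $\alpha^2\neq1$. Hence $n_i\ge2$. The bound $n_id_i\le2n+1$ now forces $n_i=2$ and $d_i=n$. So $\tau_i$ is symplectic, which means that its central character is trivial. For even $n$ the remaining summand is a character, and it is trivial because the parameter has determinant one. Thus $\pi$ is an Ikeda lift of a quadratic twist of $\tau_i$.
\end{proof}

\section{The Hasse principle}\label{s:main}

\subsection{The main result}

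\begin{theorem}\label{t:main}
Let $n\ge2$, and let $k-\frac n2$ be an integer $\ge2$. Let $\pi\subset\mathfrak S^n_k$ be irreducible, and let $V$ be a positive definite rational quadratic space of dimension $n$. Let $S$ be a finite set of primes, containing $2$, outside which $\pi$ and $V$ are unramified.
\begin{enumerate}
\item If $\pi$ is not an Ikeda lift, then $V$ occurs in $\pi$ if and only if it occurs in $\pi_p$ for all $p\in S$.
\item If $\pi$ is an Ikeda lift of $\tau$, then $V$ occurs in $\pi$ if and only if it occurs in $\pi_p$ for all $p\in S$ and $L(\frac12,\tau\otimes\chi_{\det V})\ne0$.
\end{enumerate}
\end{theorem}
\begin{proof}
The local conditions are necessary by~\eqref{e:equiv}. Suppose that $V=M\oplus d$ occurs in an Ikeda lift of $\tau$. Then $d$ occurs in a constituent of $\FJ_M(\pi)$. By Lemma~\ref{l:ikedaFJ}, the Shimura--Waldspurger lift of this constituent is $\tau\otimes\chi_{\det M}$. Waldspurger's theorem~\cite{W1,W2} gives $L(\frac12,\tau\otimes\chi_{\det M}\chi_d)\neq0$. This proves necessity.

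Conversely, suppose that the stated conditions hold. For $n\ge3$, let $M$, $W$, $S'$ and $\sigma$ be as in Proposition~\ref{p:descent}. For $n=2$, take $W=V$, $S'=S$ and $\sigma=\pi$. The weight of $\sigma$ is the integer $k-\frac n2+1\ge3$. Put $\chi=\chi_{-\det W}$. We claim that $L^{S'}(s,\sigma\times\chi)$ has no zero at $s=1$.

Suppose first that $\pi$ is not an Ikeda lift. For $n=2$ the claim follows at once from Lemma~\ref{l:class}. For $n\ge3$, Proposition~\ref{p:recognize} shows that part (2) of Proposition~\ref{p:descent} applies. This excludes the second alternative of Lemma~\ref{l:class}, and the claim follows again.

If $\pi$ is an Ikeda lift of $\tau$, then Lemma~\ref{l:ikedaFJ} gives, for a sufficiently large finite set $\Sigma$,
\[
L^{\Sigma}(s,\sigma\times\chi)=L^{\Sigma}(s,\chi)\,
L^{\Sigma}(s+\tfrac12,\tau\otimes\chi_{\det V})\,
L^{\Sigma}(s-\tfrac12,\tau\otimes\chi_{\det V}).
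\]
By hypothesis this is non-zero at $s=1$. Restoring Euler factors cannot create a zero, so the claim holds in this case too.

By Theorem~\ref{t:two}, $W$ occurs in $\sigma$. By~\eqref{e:FJ}, $M\oplus W\simeq V$ occurs in $\pi$.
\end{proof}

\subsection{Forms of level one}

\begin{corollary}\label{c:level1}
Let $n\ge4$ be even, and let $F$ be a cuspidal Hecke eigenform for $Sp(2n,\Z)$ of weight $k\ge\frac n2+2$ whose standard Satake parameters all have absolute value one. Then every positive definite rational matrix of size $n$ is $GL_n(\Q)$-equivalent to a matrix $T$ with $a(F,T)\ne0$.
\end{corollary}
\begin{proof}
The module $\pi$ generated by $F$ is irreducible. It is tempered at every prime, so it is not an Ikeda lift. By the Iwasawa decomposition, it is spanned by the translates of $F$ under the rational Siegel parabolic. In view of~\eqref{e:equiv}, a class which occurs in $\pi$ meets the support of $F$. By Theorem~\ref{t:main}, it suffices to show that every $V$ occurs in every $\pi_p$.

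By~\cite{Keys}, an unramified unitary principal series of $G_n(\Q_p)$ has length two if one of the inducing characters has order two, and is irreducible otherwise. Hence $\pi_p$ is fully induced from a representation $\mu_1\otimes\dots\otimes\mu_{n-1}\otimes\rho$ of $GL_1^{n-1}\times SL_2$, with $\rho$ unramified and tempered. Such a $\rho$ is $\psi$-generic.

We induce from the parabolic opposite to the standard one. Let $N_1\subset N$ be the upper unipotent subgroup of $SL_2$. Restriction to $N$ maps the functions supported in the open cell onto the compactly induced module $\operatorname{ind}_{N_1}^N\rho$. This module has non-zero $\psi_T$-coinvariants whenever $T_{nn}=1$. By exactness, $\pi_{p,T}\ne0$ for all such $T$. Finally, a quadratic space of dimension at least four over $\Q_p$ represents $1$.
\end{proof}

\end{document}
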